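\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\def\Prim{\operatorname{Prim}}
\def\Witt{\operatorname{Witt}}
\def\Res{\operatorname{Res}}
\def\Kos{\operatorname{Kos}}
\def\Frob{\operatorname{Frob}}
\def\Cr{\operatorname{Cr}}
\def\gr{\operatorname{gr}}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\bd{\mathbf d}
\def\one{\mathbf 1}
\def\fm{\mathfrak m}
\def\fc{\mathfrak c}
\def\pD{{}^pD}

\begin{document}

\title[Moments of Dirichlet $L$-functions ramified at one place]{Integral moments of Dirichlet $L$-functions ramified at one place over function fields}
\author{Claude}
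\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the CFKRS prediction, with a power saving, for all integral moments of the $L$-functions of primitive even Dirichlet characters modulo $x^{n+1}$ over $\mathbb F_q$. The characteristic is arbitrary, $q$ is fixed and large in terms of the order of the moment, and $n\to\infty$. Sawin had obtained this formula under a hypothesis on the vanishing of cohomology. We avoid the hypothesis by using vanishing cycles to show that the moments nearly satisfy a linear recurrence in $n$. We also show that the strongest forms of the hypothesis are false.
\end{abstract}

\maketitle

\section{Introduction}

The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, carried over to function fields in \cite{AK}, predicts all main terms of the integral moments of a family of $L$-functions. For quadratic characters over $\mathbb F_q(T)$ the prediction is now a theorem when $q$ is large in terms of the order of the moment \cite{BDPW,MPPRW}; see \cite{Wang} for ratios. Here we prove it for the unitary family that corresponds to the Riemann zeta function on the critical line.

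\begin{defi}
Let $S_{n,q}$ be the set of the $q^n-q^{n-1}$ primitive even characters $\psi$ of $(\mathbb F_q[x]/x^{n+1})^\times$, viewed as functions $\chi(f)=\psi(x^{\deg f}f(1/x))$ of monic $f\in\mathbb F_q[T]$. Put
\[\lambda_d(\chi)=q^{-d/2}\sum_{\deg f=d}\chi(f),\qquad L(\tfrac12-\alpha,\chi)=\sum_{d=0}^{n-1}\lambda_d(\chi)q^{d\alpha}.\]
The functional equation is $\lambda_{n-1-d}(\chi)=\epsilon_\chi\overline{\lambda_d(\chi)}$, with $|\epsilon_\chi|=1$.
\end{defi}

Fix integers $r,s\geq1$; implied constants depend only on these unless indicated. Let $\Lambda$ be the set of $s$-element subsets of $\{1,\dots,r+s\}$, and put
\[R=\max(r,s),\qquad m=|\Lambda|=\binom{r+s}{s},\qquad C=(R+2)^{R+1}.\]
For $S\in\Lambda$, with $|f|=q^{\deg f}$, let $\mathcal D_S(\alpha)$ be the meromorphic continuation of
\[\sum_{\substack{f_1,\dots,f_{r+s}\text{ monic}\\ \prod_{i\notin S}f_i/\prod_{i\in S}f_i\in T^{\mathbb Z}}}\ \prod_{i\notin S}|f_i|^{-\frac12+\alpha_i}\prod_{i\in S}|f_i|^{-\frac12-\alpha_i}.\]

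\begin{theo}\label{main}
Let $q\geq(2C)^{4R}$ be a prime power, let $n\geq1$, and let $\alpha_1,\dots,\alpha_{r+s}$ be imaginary. Then
\begin{multline*}
\frac1{q^n-q^{n-1}}\sum_{\chi\in S_{n,q}}\epsilon_\chi^{-s}\prod_{i=1}^{r+s}L(\tfrac12-\alpha_i,\chi)\\
=\sum_{S\in\Lambda}\mathcal D_S(\alpha)\prod_{i\in S}q^{(n-1)\alpha_i}+O\left(n^{r+s}C^nq^{m+2-\frac n{4R}}\right).
\end{multline*}
\end{theo}

The sum over $S$ is holomorphic near the imaginary axes, although its terms have poles. It is the CFKRS prediction \cite[Remark 1.7]{S20}; our $S$ is the complement of the set so named there. For $r=s=k$ and $\alpha=0$ it is a polynomial $Q_{k,q}(n)$ of degree $k^2$ \cite[Lemma 3.7]{S20}, and we obtain the following.

\begin{cor}\label{absolute}
If $q\geq(2(k+2)^{k+1})^{8k}$, then
\[\frac1{q^n-q^{n-1}}\sum_{\chi\in S_{n,q}}|L(\tfrac12,\chi)|^{2k}=Q_{k,q}(n)+O_{k,q}\left(q^{-\frac n{8k}}\right).\]
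\end{cor}

\begin{remark}
The closest earlier work is that of Sawin \cite[Theorem 1.4]{S20}, who derived this formula, with error $O(n^{r+s}C^nq^{(w-n)/2})$, from a hypothesis $\operatorname H(n,r,s,w)$ recalled in Section \ref{s-hyp}. He obtained unconditional results for $s=0$ \cite{S21}, and for $s=1$ in characteristic $p>2r$ \cite[Corollary 5.4]{S20}. In the latter case his exponent $\frac1{2r}-\frac1p$ is better than our $\frac1{4r}$ once $p>4r$. The limit $q\to\infty$ is governed by Katz's equidistribution theorem \cite{K13}. For fixed $q$, the leading term of the fourth moment to a single modulus was found in \cite{Tamam,AY}. We know of no earlier asymptotic for the sixth or any higher absolute moment of this family with $q$ fixed.
\end{remark}

It was suggested in \cite[Remark 1.9(6)]{S20} that the hypothesis might hold with $w$ bounded, which would give nearly square-root cancellation for large $q$. This is not the case.

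\begin{theo}\label{false}
In every characteristic there are infinitely many $n$ such that $\operatorname H(n,4,4,w)$ is false for all $w<n/3$.
\end{theo}

\begin{remark}
The full conjecture asks for an error $O(q^{-(1/2-\varepsilon)n})$ for every $q$, and we do not prove this. The restriction on $q$ comes from exponential Betti number bounds. Theorem \ref{false} does not contradict the conjecture, since the cohomology need not be pure. We also do not decide whether the hypothesis holds with $w=(1-c)n$ for some $c>0$.
\end{remark}

We now outline the proof of Theorem \ref{main}. The predicted main term is a combination of $m$ geometric progressions in $n$. It is enough to show that the moments nearly satisfy the corresponding recurrence (Proposition \ref{recurrence}), because orthogonality then identifies one coefficient and the functional equation gives the others.

Each coefficient of the moment counts solutions of a congruence. Introducing a Lagrange multiplier $\omega$, a polynomial of degree $n-1$, we express the count as a trace on a stalk of a complex of vanishing cycles. At a critical point every simple nonzero root of $\omega$ carries a label in $\Lambda$, and moving such a root away from the origin lowers $n$ by one. The recurrence is the Euler characteristic of a Koszul complex formed from these $m$ operations. We show that this complex is exact in a linear range of degrees. Deligne's bound on weights controls the other degrees.

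The varieties we start from were studied in \cite{HM,S21,S20}, and our use of the logarithmic derivative comes from \cite[Lemma 2.3]{S21}. The multiplier is the device known as dimensional reduction \cite{Davison}. The strategy is modeled on homological stability arguments \cite{EVW,RW,GKR} and on factorizable perverse sheaves \cite{KS}. Those arguments are topological and do not apply directly, since in characteristic $p$ our complex near one root of $\omega$ may depend on the positions of all the others. Our substitutes borrow from cohomological inclusion--exclusion \cite{DH}, representation stability \cite{CEF} and weight truncation \cite{Morel}.

\section{Vanishing cycles}\label{s-van}

In this section and the next, varieties are over $\mathbb F_p$ and sheaves are constructible $\Ql$-sheaves. We identify $\Ql$ with $\mathbb C$. An eigenvalue $\gamma$ of geometric Frobenius has weight $2\log_p|\gamma|$. A sheaf is \emph{constant} if it is pulled back from $\operatorname{Spec}\mathbb F_p$. We write $\mathbb D$ for Verdier duality, and $\Ql{}_{,Y}$ for the constant sheaf on $Y$ extended by zero. We use two properties of the perverse $t$-structure \cite[\S4]{BBD}.
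\begin{itemize}
\item[(P1)] An object of $\pD^{\geq k}$ supported in dimension $\leq\delta$ has stalks in degrees $\geq k-\delta$.
\item[(P2)] Restriction to the zero set of $c$ functions sends $\pD^{\geq k}$ into $\pD^{\geq k-c}$.
\end{itemize}

\subsection{Quadratic terms}

Let $W$ be a function on a variety $X$, and let $i$ be the inclusion of $\{W=0\}$. We use the inertia invariants of the vanishing cycles \cite[XIII]{SGA7}, namely $\phi_W(\mathcal K)=R\Gamma(I,R\Phi_W\mathcal K)[-1]$. There is a distinguished triangle
\begin{equation}\label{triangle}
i^!\mathcal K\to\phi_W(\mathcal K)\to i^*\mathcal K(-1)[-1].
\end{equation}
The functor $\phi$ commutes with proper pushforward. It has transitive base change maps $g^*\phi_W\to\phi_{W\circ g}\,g^*$, which are isomorphisms for smooth $g$. If $X$ is smooth, then $\phi_W(\Ql)$ is supported on the critical points with $W=0$, and it lies in $\pD^{\geq\dim X}$ by \eqref{triangle} and (P2). The next lemma is a form of Kn\"orrer periodicity.

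\begin{lemma}\label{quadratic}
Let $W_0$ be a function on a smooth variety $B$. Let $W=W_0+\sum_{i=1}^c\xi_i\zeta_i$ on $B\times\mathbb A^{2c}$, and let $X_0=\{\xi=0\}$. Then $\phi_W(\Ql)$ is supported on $\{\xi=\zeta=0\}$, and along this set the Gysin map $\phi_W(\Ql{}_{,X_0})\to\phi_W(\Ql)[2c](c)$ is an isomorphism.
\end{lemma}

\begin{proof}
The first claim is clear. Gysin maps compose, so for the second we may take $c=1$. Let $\rho$ be the blow-up of $B\times\mathbb A^1_\xi\times\mathbb A^1_t$ along $\{\xi=0,\ t=W_0\}\cong B$. One chart is $B\times\mathbb A^2$, with $t=W$. On the other chart $t$ is a coordinate. So $\phi_t(\Ql)$ on the blow-up is supported on $\{\xi=\zeta=0\}$, which $\rho$ maps isomorphically to the center. We have $R\rho_*\Ql[2](1)=\Ql[2](1)\oplus\Ql{}_{,B}$, where the second summand is embedded by the Gysin map of the exceptional divisor. The functor $\phi_t$ kills the first summand, and the claim follows.
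\end{proof}

\subsection{Moments as stalks}

Put $N=n-1$. For $\bd=(d_1,\dots,d_r;e_1,\dots,e_s)$ let $a=\sum d_i$, $b=\sum e_j$, and
\[M_N(\bd)=\frac1{|S_{N+1,q}|}\sum_{\chi\in S_{N+1,q}}\prod_i\lambda_{d_i}(\chi)\prod_j\overline{\lambda_{e_j}(\chi)}.\]
We set $M_N(\bd)=0$ if $N$ or an entry of $\bd$ is negative.

Let $(f,g)$ range over tuples of monic polynomials $f_i,g_j$ of degrees $d_i,e_j$. Put $F=\prod f_i$ and $G=\prod g_j$. Multiply the one of lower degree by $T^{|a-b|}$ to get polynomials $F^+,G^+$ of equal degree, and write
\[\Theta=F^+/G^+=1+c_1T^{-1}+c_2T^{-2}+\cdots.\]
Let $Z_k=\{c_1=\dots=c_k=0\}\subseteq\mathbb A^{a+b}$. Orthogonality of characters gives
\begin{equation}\label{orth}
(1-q^{-1})M_N(\bd)=q^{-\frac{a+b}2}\left(|Z_{N+1}(\mathbb F_q)|-q^{-1}|Z_N(\mathbb F_q)|\right).
\end{equation}

Write $\Res$ for the coefficient of $T^{-1}$ at infinity, which is the sum of the finite residues. Fix an integer $U$, large in terms of $N$ and $\bd$, and put $\Delta=N+U+1$. We use three smooth varieties, each with a function $W$.
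\begin{itemize}
\item $E_\bd$ consists of triples $(f,g,v)$ with $v$ a residue class modulo $G^+$. Here $W=\Res(v\Theta)$.
\item $X$ consists of $(u,\omega,f,g)$ with $\omega$ monic of degree $N$, and $u$ a polynomial of degree $\leq U$ prime to $T\omega FG$. Here $W=\Res(u\omega\Theta)$.
\item $X^1\cong\mathbb A^{N+a+b}$ is the slice $u=1$ of $X$.
\end{itemize}
Denote the complex $\phi_W(\Ql)[a+b](\frac{a+b}2)$ on these by $P^E$, $P$ and $P^1$ respectively. Then $P\in\pD^{\geq\Delta}$ and $P^1\in\pD^{\geq N}$. The \emph{origin} $0\in X^1$ is the point where $\omega,f_i,g_j$ are all powers of $T$.

\begin{lemma}\label{stalk}
The weights of $H^j(P^1_0)$ are at least $j$. For every power $q$ of $p$,
\[\sum_j(-1)^j\operatorname{tr}\left(\Frob_q^{-1},H^j(P^1_0)\right)=(-1)^{a+b}(1-q^{-1})M_N(\bd).\]
\end{lemma}

\begin{proof}
Let $\delta=N+a+b$ and $H=\{W=0\}\subseteq X^1$. Scaling the roots of all the polynomials contracts $X^1$ to the origin and preserves $H$. Hence $(i^!\Ql)_0=R\Gamma_H(X^1,\Ql)$, whose cohomology in degree $k$ is $H_c^{2\delta-k}(H)^\vee(-\delta)$. This has weights $\geq k$ by \cite{Deligne}, so \eqref{triangle} gives the first claim.

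The triangle also shows that $\Frob_q^{-1}$ has trace $q^{-\delta}|H(\mathbb F_q)|-q^{-1}$ on $\phi_W(\Ql)_0$. For fixed $(f,g)$, the equation $W=0$ has $q^{N-1}$ solutions $\omega$ off $Z_N$, none on $Z_N\setminus Z_{N+1}$, and $q^N$ on $Z_{N+1}$. The trace is therefore $q^{-a-b}(|Z_{N+1}(\mathbb F_q)|-q^{-1}|Z_N(\mathbb F_q)|)$. Now use \eqref{orth}.
\end{proof}

\subsection{Local structure}

In this subsection we show that simple roots of $\omega$ can be split off, and that the variable $u$ does not change the stalk at the origin in low degrees.

For $S\in\Lambda$ let $I_S=S\cap\{1,\dots,r\}$ and $J_S=\{j\leq s: r+j\notin S\}$. This identifies $\Lambda$ with the set of pairs of subsets of equal size. Let $\one_S$ be the indicator vector of $(I_S;J_S)$. Given $k=(k_S)\in\mathbb N^\Lambda$, put
\[N'=N-\sum k_S,\qquad\bd'=\bd-\sum k_S\one_S.\]
We assume these are nonnegative, and we mark objects attached to them with a prime. For monic $D_S$ of degree $k_S$, with product $D$, define
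\[\nu(u,\omega',f',g',(D_S))=\Bigl(u,\ \omega'D,\ \bigl(f_i'\prod_{S:\,i\in I_S}D_S\bigr)_i,\ \bigl(g_j'\prod_{S:\,j\in J_S}D_S\bigr)_j\Bigr).\]
Let $\Omega_k$ be the space of such tuples with $D$ squarefree and prime to $T\omega'F'G'$, and with $u$ prime to $T\omega'F'G'D$. Define $\pi:\Omega_k\to E_{\bd'}$ by $\pi=(f',g',u\omega'D\bmod G'^+)$.

\begin{lemma}\label{split}
\begin{enumerate}
\item On $\Omega_k$ we have $\nu^*P\cong\pi^*P^E$. Up to a shift and twist, also $\nu^*\mathbb DP\cong\pi^*\mathbb DP^E$.
\item If $\deg G'^+\leq N$, the base change map $P|_{X^1}\to P^1$ is an isomorphism at each point of $\nu(\Omega_k)\cap X^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(\omega',(D_S))\mapsto\omega$ is \'etale on $\Omega_k$. Since $u$ and $\omega$ are coprime, the derivative of $(u,\omega)\mapsto u\omega$ is onto the polynomials of degree $\leq N+U$. So $\pi$ is smooth. With $u=1$ we still obtain all polynomials of degree $<N$, so $\pi$ is smooth on the slice if $\deg G'^+\leq N$.

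Order the roots $z_l$ of each $D_S$ to get a Galois \'etale cover $\widetilde\Omega$ of $\Omega_k$. For a root $z_l$ of $D_S$, introduce variables $x_{l,i},y_{l,i}$ with $1\leq i\leq|I_S|$. Replace the factor $T-z_l$ by $T-x_{l,i}$ in the $i$th of the polynomials $f$ indexed by $I_S$, and by $T-y_{l,i}$ in the $i$th of the polynomials $g$ indexed by $J_S$. This gives a smooth variety $\widetilde X$ containing $\widetilde\Omega=\{x_{l,i}=y_{l,i}=z_l\}$, with a map to $X$ that is \'etale along $\widetilde\Omega$. We work near $\widetilde\Omega$.

Put $\xi_{l,i}=y_{l,i}-x_{l,i}$. Then $\Theta=\Theta'\prod_l\Theta_l$, where
\[\Theta_l=\prod_i\frac{T-x_{l,i}}{T-y_{l,i}}=1+\sum_i\frac{\xi_{l,i}}{T-y_{l,i}}\prod_{i'>i}\Bigl(1+\frac{\xi_{l,i'}}{T-y_{l,i'}}\Bigr).\]
The residues of $u\omega\Theta$ at the roots of $G'^+$ add up to $W\circ\widetilde\pi$, where $\widetilde\pi=(f',g',u\omega\prod_l\Theta_l\bmod G'^+)$ extends $\pi$. Near $z_l$ we have $u\omega\Theta=h_l(T)(T-z_l)\Theta_l$ with $h_l$ a unit. Summing the remaining residues gives
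\[W=W\circ\widetilde\pi+\sum_{l,i}\xi_{l,i}\zeta_{l,i},\qquad\zeta_{l,i}\equiv h_l(z_l)\Bigl(y_{l,i}-z_l+\sum_{i'>i}\xi_{l,i'}\Bigr)\]
modulo the square of the ideal of $\widetilde\Omega$. So the $2c$ functions $\xi,\zeta$ cut out $\widetilde\Omega$ transversally, where $a+b=a'+b'+2c$. Hence $(\widetilde\pi,\xi,\zeta):\widetilde X\to E_{\bd'}\times\mathbb A^{2c}$ is smooth.

By Lemma \ref{quadratic}, $P$ is supported on $\widetilde\Omega$, and the Gysin map of $\{\xi=0\}$ identifies it there with $\pi^*P^E$. This map is defined on the quotient by the free action of $\prod S_{k_S}$, because $\{\xi=0\}$ and $\widetilde\pi$ are invariant. This gives the first isomorphism in (1). The second follows from the statement about supports and the smoothness of $\pi$. In case (2), both $\widetilde X$ and its slice $u=1$ are smooth over $E_{\bd'}\times\mathbb A^{2c}$, and we use transitivity of base change.
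\end{proof}

Let $\Cr_{N,\bd}$ be the set of $(\omega,f,g)$ with $F^+=G^+$ and with every $f_i$ and $g_j$ dividing $\omega$. It is finite over the space of $\omega$. At a point of $\Cr_{N,\bd}$, a simple nonzero root of $\omega$ is a root of exactly the $f_i$ with $i\in I_S$ and the $g_j$ with $j\in J_S$, for a unique $S\in\Lambda$. We call $S$ its \emph{color}. Removing all such roots leaves the \emph{core} $(\omega',f',g')$. Since $F'^+=G'^+$, and one of these is $F'$ or $G'$, we have
\begin{equation}\label{divides}
G'^+\mid\omega'^R.
\end{equation}

\begin{lemma}\label{compare}
The complex $P$ is supported where $(\omega,f,g)\in\Cr_{N,\bd}$. If $N\geq2R$, then $H^j(P_0)\cong H^j(P^1_0)$ for $j<\frac N{2R}-1$.
\end{lemma}

\begin{proof}
At a critical point of $W$ on $X$, varying $u$ and $\omega$ gives $c_1=\dots=c_{N+U+1}=0$, so $\Theta=1$. Varying $f_i$ gives $\Res(u\omega h/f_i)=0$ for all $h$ of degree $<d_i$, so $f_i\mid\omega$. Likewise $g_j\mid\omega$. On $X^1$, the same computation shows that the critical points with $W=0$ satisfy
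\begin{equation}\label{crit}
\Theta=1+O(T^{-N-2}),\qquad f_i\mid\omega,\qquad g_j\mid\omega.
\end{equation}

By (P2), the cone of $P|_{X^1}\to P^1$ lies in $\pD^{\geq N-1}$. By (P1), it suffices to show that it is supported in dimension $\leq N-\frac N{2R}$. The set \eqref{crit} is finite over the space of $\omega$. So we may ignore those $\omega$ whose zero or repeated roots have total multiplicity at least $N/R$, as they form a set of at most this dimension. At the remaining points with $\Theta=1$, the cone vanishes by \eqref{divides} and Lemma \ref{split}(2).

Suppose then that $\Theta\neq1$. Write $\Theta=\Psi^Q$ and $\Psi=\prod_l(1-\gamma_l/T)^{m_l}$. Here the $\gamma_l$ are the distinct nonzero roots of $\omega$, the integer $Q$ is a power of $p$, and some $m_l$ is prime to $p$. By \eqref{crit},
\[Q|m_l|\leq R\operatorname{ord}_{\gamma_l}\omega,\qquad\sum_lQ|m_l|\geq N+2.\]
If $Q>R$, every $\gamma_l$ with $m_l\neq0$ is repeated, and $\omega$ is one of the polynomials already ignored.

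If $Q\leq R$, then $\Psi=1+O(T^{-t-1})$ with $t=\lceil(N+2)/Q\rceil-1\geq\frac N{2R}$. The logarithmic derivative $\sum_lm_l\gamma_l/(T(T-\gamma_l))$ is nonzero and is $O(T^{-t-2})$. So more than $t$ of the $m_l$ are prime to $p$. Fix all multiplicities, which can be done in finitely many ways. The $t$ equations $\Psi=1+O(T^{-t-1})$ in the $\gamma_l$ have Jacobian matrix equivalent to $(m_l\gamma_l^i)_{0\leq i<t}$, which has rank $t$. They therefore define a set of dimension $\leq N-t$.
\end{proof}

\section{A recurrence in the conductor}\label{s-rec}

We first resolve $P$ by simpler complexes, and show that a Koszul complex formed from the stalks of each of these is exact in low degrees. We then transfer this to $P$ by an argument with weights.

\subsection{Free complexes}

Let $\mathcal X\subseteq X$ be the set where $(\omega,f,g)\in\Cr_{N,\bd}$. For $k$ as before, let $\mathcal B_k\subseteq\Cr_{N',\bd'}$ be the closed set where $\omega'$ has no simple nonzero root. Its dimension is at most $N'/2$. Let $Y_k$ be the space of $(c,u,(D_S))$ with $c=(\omega',f',g')\in\mathcal B_k$, with $D_S$ any monic polynomial of degree $k_S$, and with $u$ prime to $T\omega'D$. Then $\nu:Y_k\to\mathcal X$ is finite, and
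\begin{equation}\label{dimY}
\dim Y_k\leq\Delta-N'/2.
\end{equation}
Let $Y_k^\circ=Y_k\cap\Omega_k$, and let $j_k$ be its inclusion in $Y_k$. It is the preimage of the stratum of $\mathcal X$ with exactly $k_S$ simple nonzero roots of each color $S$, and it maps to this stratum by a universal homeomorphism.

Put $\fm=\omega'^{R-1}$. Let $\mathcal U_k$ be the vector bundle over $\mathcal B_k$ of residue classes modulo $\fm$, and define $\mu:Y_k\to\mathcal U_k$ by $\mu=(c,uD\bmod\fm)$. The letter $\mathcal Q$ will denote a sheaf on $\mathcal U_k$ that vanishes outside the units.

\begin{defi}
A complex on $\mathcal X$ is \emph{free} if it has the form $\nu_*\mathcal R$, where $\mathcal R=\mathbb D(\mu^*\mathcal Q)[i]$ for some $k,\mathcal Q,i$, and $\mathcal R\in\pD^{\geq\Delta}$.
\end{defi}

\begin{lemma}\label{resolution}
The complex $P$ is an iterated extension of free complexes.
\end{lemma}

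\begin{proof}
Call a sheaf on $\mathcal X$ \emph{local} if its pullback to each $Y_k^\circ$ has the form $\mu^*\mathcal Q$. By Lemma \ref{split}(1) and \eqref{divides}, the sheaves $\mathcal H^i(\mathbb DP)$ are local. Their supports have dimension $\leq-\Delta-i$. By duality it suffices to prove the following claim. A local sheaf supported in dimension $\leq\delta$ is an iterated extension of complexes $\nu_*\mu^*\mathcal Q[-l]$ with $\dim\operatorname{supp}\mu^*\mathcal Q\leq\delta-l$.

We induct on $\delta$. Filtering by the number of simple nonzero roots reduces us to a sheaf $\nu_*j_{k!}j_k^*\mu^*\mathcal Q$. Define $\mathcal N$ by
\[0\to\nu_*j_{k!}j_k^*\mu^*\mathcal Q\to\nu_*\mu^*\mathcal Q\to\mathcal N\to0.\]
Since $u$ varies freely, the fibers of $\mu$ over the units are irreducible of constant dimension, and each meets $Y_k^\circ$. Hence the middle term is supported in dimension $\leq\delta$, and $\mathcal N$ in dimension $\leq\delta-1$. It remains to see that $\mathcal N$ is local.

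On the stratum $k$ it vanishes, and elsewhere it equals $\nu_*\mu^*\mathcal Q$. Take a point $(c^\flat,u,(D_S^\flat))$ of $Y_{k^\flat}^\circ$. Its preimages in $Y_k$ are the points $(c,u,(D_S^\flat D_S''))$ such that $c$ and $(D''_S)$ combine under $\nu$ to give $c^\flat$. This condition involves only $c^\flat$. The value of $\mu$ at such a preimage is $(c,uD^\flat D''\bmod\fm)$, and $\fm$ divides the modulus $\fm^\flat$ of $c^\flat$. By base change for finite maps, $\nu_*\mu^*\mathcal Q$ on $Y^\circ_{k^\flat}$ is therefore pulled back from $\mathcal U_{k^\flat}$.
\end{proof}

\subsection{Stalks of free complexes}

We restrict complexes to two families in $X$. The first is $\sigma(u)=(u,T^N,(T^{d_i}),(T^{e_j}))$, for $u(0)\neq0$. The second, for $z\in\mathbb A^\Lambda$, is the point $\iota(z)$ with $u=1$ and
\begin{gather*}
\omega=T^N\prod_S\Bigl(1-\frac{z_S}T\Bigr),\\
f_i=T^{d_i}\prod_{S:\,i\in I_S}\Bigl(1-\frac{z_S}T\Bigr),\qquad g_j=T^{e_j}\prod_{S:\,j\in J_S}\Bigl(1-\frac{z_S}T\Bigr).
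\end{gather*}
It is defined on the closed set where these are polynomials, and $\iota^*$ will include extension by zero to $\mathbb A^\Lambda$. Call $z$ \emph{separated} if its nonzero coordinates are distinct.

In an affine space, let $O_A$ be the stratum where the nonzero coordinates are those indexed by $A$. A \emph{cube sheaf} is a sheaf that is constant on each $O_A$. It amounts to a commutative cube of Frobenius modules $V(A)$, with cospecialization maps $V(A)\to V(A')$ for $A\subseteq A'$. Its \emph{total complex} has $\bigoplus_{|A|=h}V(A)\otimes\det A$ in degree $h$, where $\det A$ is the top exterior power of $\Ql^A$. We call the sheaf \emph{acyclic} if this complex is exact.

\begin{lemma}\label{free}
Let $\nu_*\mathcal R$ be free, and suppose $2Rj+m+3\leq N$ and $N\geq m$. Then $\sigma^*\mathcal H^j(\nu_*\mathcal R)$ is constant. On the separated points, $\iota^*\mathcal H^j(\nu_*\mathcal R)$ agrees with an acyclic cube sheaf.
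\end{lemma}

\begin{proof}
Put $K=\sum k_S$ and $t=\lfloor j-N'/2\rfloor$. If $t<0$, then $\mathcal H^j(\mathcal R)=0$ by (P1) and \eqref{dimY}. So assume $t\geq0$, whence $N'\leq2j$. The hypothesis then gives
\begin{equation}\label{room}
K-m-1\geq2t+2,\qquad K_1:=K-m-1-t>(R-1)N'=\deg\fm.
\end{equation}

Let $\widetilde Y$ be the space of $(c,u,z_1,\dots,z_K)$, with $D=\prod(T-z_l)$. On it let $\widetilde{\mathcal R}=\mathbb D(\mu^*\mathcal Q)[i]\in\pD^{\geq\Delta}$ and $\mathcal H=\mathcal H^j(\widetilde{\mathcal R})$. A partition $\fc$ of $\{1,\dots,K\}$ into blocks has a Young subgroup $S_\fc$. The same formula defines a complex $\mathcal R_\fc$ on $\widetilde Y/S_\fc$, and this is the invariant part of the pushforward of $\widetilde{\mathcal R}$. The partition by colors gives $\mathcal R$. Let $o\in\mathcal B_k$ be the origin, and let $\widetilde O_A\subseteq\widetilde Y$ be the set where $c=o$ and $z\in O_A$.

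\emph{Step 1: smooth factorizations.} Consider some singleton blocks whose coordinates $z_l$ are not roots of $\omega'$. Then $\mu$ factors through the map that forgets these $z_l$ and replaces $u$ by $u\prod(T-z_l)\bmod\fm$. This map is smooth. We may in addition forget the polynomial of a block of size $K_1$, multiplying it into the residue class. The map is still smooth, as $K_1>\deg\fm$ and $u$ is a unit modulo $\fm$. Up to shift and twist, duality commutes with smooth pullback. So $\mathcal R_\fc$ is pulled back along these maps.

In particular, the transposition $(l\,l')$ acts trivially on the stalk of $\widetilde{\mathcal R}$ wherever $z_l=z_{l'}$ is not a root of $\omega'$.

\emph{Step 2: long first rows.} Let $|A|\leq m+1$. The symmetric group of the complement $A^c$ acts on the stalks of $\mathcal H$ along $\widetilde O_A$. We claim that every constituent $[\kappa]$ has $\kappa_1\geq|A^c|-t$.

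Suppose not. As $|A^c|\geq2t+2$, the transpose of $\kappa$ dominates $(2^{t+1},1,\dots,1)$. By Young's rule, $[\kappa]$ contains the sign character of a subgroup $(S_2)^{t+1}$ generated by disjoint transpositions. Restrict $\widetilde{\mathcal R}$ to the fixed locus of this subgroup. The result lies in $\pD^{\geq\Delta-t-1}$ by (P2). By Step 1, its sign part is supported where each of the $t+1$ pairs sits at a root of $\omega'$. That set has dimension $\leq\Delta-N'/2-2(t+1)$. By (P1), the sign part has stalks in degrees $\geq N'/2+t+1>j$, a contradiction.

\emph{Step 3: constancy.} Keep $|A|\leq m+1$. Let $\fc$ have one block of size $K_1$ inside $A^c$, and singletons otherwise. Apply Step 1 to this block and the elements of $A$. Since $T^{K_1}\equiv0\bmod\fm$ at $o$, the resulting map sends $\widetilde O_A$ to a single rational point. So the $S_\fc$-invariants of $\mathcal H|_{\widetilde O_A}$ are constant. By Step 2, every constituent has nonzero $S_\fc$-invariants. Hence $\mathcal H|_{\widetilde O_A}$ is constant, say with value $V(A)$.

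\emph{Step 4: exactness.} Setting $u=1$, we obtain an $S_K$-equivariant complex
\[\mathsf C^h=\bigoplus_{|A|=h}V(A)\otimes\det A,\qquad0\leq h\leq m+1.\]
Let $\fc$ be any partition. A set $A$ that meets a block twice contributes nothing to $\mathsf C^{S_\fc}$. Indeed, the relevant transposition acts by $-1$ on $\det A$, and trivially on $V(A)$ by Step 1. Now restrict $\mathcal H^j(\mathcal R_\fc)$ to the family where $c=o$, $u=1$, and each block $\mathfrak b$ has polynomial $T^{|\mathfrak b|-1}(T-z_{\mathfrak b})$. Then $\mathsf C^{S_\fc}$ is the total complex of this sheaf, in degrees $\leq m+1$.

Take $\fc$ to have one block $\mathfrak b$ of size $K_1$, and singletons otherwise. At $o$ we have $T^{K_1-1}(T-z_{\mathfrak b})\equiv0\bmod\fm$. By Step 1, the sheaf is pulled back along the projection forgetting $z_{\mathfrak b}$. Its cospecialization maps in that direction are isomorphisms, so $\mathsf C^{S_\fc}$ is exact in degrees $\leq m$.

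By Step 2 and the branching rule, every constituent of $\mathsf C^h$ has first row at least $K_1$, and so has nonzero invariants under this $S_\fc$. Thus $\mathsf C$ itself is exact in degrees $\leq m$. The partition by colors has at most $m$ blocks, so its cube sheaf is acyclic.

\emph{Step 5: the two families.} The only possible preimage of $\sigma(u)$ under $\nu$ is $(o,u,(T^{k_S}))$. So the first assertion is the case $A=\emptyset$ of Step 3. Let $z$ be separated. If $z_S\neq0$ for some $S$ with $k_S=0$, then $\iota(z)$ is undefined or has no preimage. Otherwise its unique preimage is $(o,1,(T^{k_S-1}(T-z_S)))$. So the second assertion follows from Step 4.
\end{proof}

\subsection{A Koszul functor}

We control $\iota^*P$ only at separated points, so we cannot directly form its total complex. In this subsection we use weights to construct a substitute.

Take the toric modification of $\mathbb A^\Lambda$ given by the barycentric subdivision of the positive orthant. For each ordering $S_1,\dots,S_m$ of $\Lambda$ it has a chart $\mathbb A^m$ with $z_{S_i}=y_1\cdots y_i$. Its boundary components $\partial_A$ are indexed by the subsets $A\subsetneq\Lambda$, where $\{y_i=0\}$ corresponds to $\{S_1,\dots,S_{i-1}\}$. Several of them meet exactly when their indices form a chain. The intersection is then smooth and geometrically irreducible, and contains the origin of a chart.

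The strict transform of $\{z_{S_i}=z_{S_j}\}$, for $i<j$, is $\{y_{i+1}\cdots y_j=1\}$, which misses the origin. Let $\Sigma$ be the complement of all these strict transforms. Its image in $\mathbb A^\Lambda$ consists of separated points, and the description of the boundary remains valid in $\Sigma$.

Let $\Sigma_A$ be the preimage of $O_A$ in $\Sigma$. It is smooth and geometrically irreducible. Let $\Sigma_{\leq A}$ be the preimage of the closure of $O_A$. For $A\neq\Lambda$ it is $\bigcup_{A'\subseteq A}\partial_{A'}$.

Call a sheaf on $\Sigma$ \emph{unipotent} if on each $\Sigma_A$ it is an iterated extension of constant sheaves. These sheaves are closed under kernels, cokernels and extensions. Let $\mathcal T$ be the category of bounded complexes with unipotent cohomology sheaves. For $\mathcal K\in\mathcal T$, let $[\mathcal K_A]_w$ be the alternating sum of the composition factors of weight $w$ of the sheaves $\mathcal H^j(\mathcal K)|_{\Sigma_A}$.

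\begin{lemma}\label{koszul}
For each real $w$ there is a triangulated functor $\Kos_w$ from $\mathcal T$ to complexes of Frobenius modules, with the following properties.
\begin{enumerate}
\item If the composition factors of weight $w$ of $\mathcal K$ lie in degrees $[x,y]$, then $\Kos_w(\mathcal K)$ has cohomology in degrees $[x,y+m]$.
\item The class of $\Kos_w(\mathcal K)$ is $\sum_A(-1)^{|A|}[\mathcal K_A]_w$.
\item $\Kos_w$ kills the pullback of an acyclic cube sheaf.
\end{enumerate}
\end{lemma}

\begin{proof}
For a smooth variety, $H^i$ has weights $\geq i$ \cite{Deligne}. By Mayer--Vietoris, the cohomology of each $\Sigma_{\leq A}$ and each $\Sigma_{\leq A}\setminus\Sigma_{\leq A'}$ has weights $\geq0$. Its weight zero part is the cohomology of the nerve of the irreducible components.

It follows first that the geometric $\operatorname{Ext}$ groups between the sheaves $\Ql{}_{,\Sigma_{\leq A}}$ have weights $\geq0$. The category $\mathcal T$ is generated by the objects $V\otimes\Ql{}_{,\Sigma_{\leq A}}$ with $V$ a one-dimensional Frobenius module. By \cite[5.1.2.5]{BBD}, there are no morphisms, in any degree, from such an object to one of strictly larger weight. So $\mathcal T$ has a semiorthogonal decomposition by weight. Let $\gr_w$ be the triangulated functor giving its part of weight $w$. In each degree and on each stratum, $\gr_w\mathcal K$ has exactly the composition factors of weight $w$ of $\mathcal K$. Define
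\[\Kos_w(\mathcal K)=\text{the weight $w$ part of }R\Gamma_{\partial_\emptyset}(\Sigma_{\overline{\mathbb F}_p},\gr_w\mathcal K).\]

For $\emptyset\neq A\neq\Lambda$, the nerves of $\Sigma_{\leq A}$ and $\Sigma_{\leq A}\setminus\partial_\emptyset$ are the order complexes of the subsets of $A$ and of the nonempty subsets of $A$. Both are contractible. For $A=\Lambda$ both spaces are smooth and connected. Hence, for $V$ of weight $w$, the functor sends $V\otimes\Ql{}_{,\Sigma_{\leq A}}$ to $0$ if $A\neq\emptyset$, and to $V$ if $A=\emptyset$. Resolving $\Ql{}_{,\Sigma_A}$ by the $\Ql{}_{,\Sigma_{\leq A'}}$ with $A'\subseteq A$, we see that it sends $V\otimes\Ql{}_{,\Sigma_A}$ to $V[-|A|]$. This proves (1) and (2).

A cube sheaf is a direct sum of cube sheaves of a single weight. For one of weight $w$, the \v Cech complex of the cover $\{z_S\neq0\}$ of $\Sigma\setminus\partial_\emptyset$ gives a natural map from its total complex to $\Kos_w$ of its pullback. By the computation above, this is an isomorphism for constant sheaves on coordinate subspaces. It is then an isomorphism in general by d\'evissage, which proves (3).
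\end{proof}

\subsection{The recurrence}

For $A\subseteq\Lambda$ put $N_A=N-|A|$ and $\bd_A=\bd-\sum_{S\in A}\one_S$.

\begin{prop}\label{recurrence}
For every prime power $q$, every $N\geq0$ and every $\bd$,
\[\sum_{A\subseteq\Lambda}(-1)^{|A|}M_{N_A}(\bd_A)=O\left(C^Nq^{m+2-\frac N{4R}}\right).\]
\end{prop}

\begin{proof}
Let $\beta=\lfloor\frac{N-2m-3}{2R}\rfloor-1$, so that
\begin{equation}\label{beta}
\tfrac12(\beta-m)\geq\tfrac N{4R}-m-2.
\end{equation}
If $\beta\leq m$, then $N$ is bounded and the exponent of $q$ is nonnegative. The claim then follows from the Riemann hypothesis for $L(\cdot,\chi)$. So assume $\beta>m$. Lemma \ref{free} now applies to every $(N_A,\bd_A)$ in degrees $j\leq\beta+1$.

We will use the following consequence of the spectral sequence of a filtration. Suppose that the cohomology of the graded pieces in degrees $\leq\beta+1$ lies in a category closed under kernels, cokernels and extensions. Then so does the cohomology of the whole complex in degrees $\leq\beta$.

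Let $P_A$ and $P_A^1$ be the complexes attached to $(N_A,\bd_A)$. They are zero if $\bd_A$ has a negative entry. By Lemmas \ref{resolution} and \ref{free}, $\mathcal H^j(\sigma^*P_A)$ is an iterated extension of constant sheaves for $j\leq\beta$. Evaluating at $u=1$ and using Lemma \ref{compare}, we see that its composition factors are those of $H^j(P^1_{A,0})$.

Let $\mathcal K$ be the pullback of $\iota^*P$ to $\Sigma$. By Lemma \ref{split}(1), $\mathcal K|_{\Sigma_A}$ is the pullback of $\sigma^*P_A$ along $u=\prod_{S\in A}(T-z_S)$. Indeed, both are pulled back from $E_{\bd_A}$ along $v=T^{N_A}u$. So $\tau_{\leq\beta}\mathcal K\in\mathcal T$, and its composition factors on $\Sigma_A$ are those of $\tau_{\leq\beta}P^1_{A,0}$, degree by degree. By Lemmas \ref{stalk} and \ref{koszul}(1),
\begin{equation}\label{upper}
H^j(\Kos_w(\tau_{\leq\beta}\mathcal K))=0\qquad\text{for }j>w+m.
\end{equation}

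On the other hand, Lemmas \ref{resolution} and \ref{free} give a sequence $0=\mathcal K_0\to\dots\to\mathcal K_l=\mathcal K$ whose successive cones have, in degrees $\leq\beta+1$, cohomology pulled back from acyclic cube sheaves. Each $\tau_{\leq\beta}\mathcal K_i$ lies in $\mathcal T$. The cone of $\tau_{\leq\beta}\mathcal K_{i-1}\to\tau_{\leq\beta}\mathcal K_i$ has the same cohomology in degrees $<\beta$ as the cone of $\mathcal K_{i-1}\to\mathcal K_i$. By Lemma \ref{koszul}(1) and (3), $\Kos_w$ sends it to a complex in degrees $\geq\beta$. Therefore
\begin{equation}\label{lower}
H^j(\Kos_w(\tau_{\leq\beta}\mathcal K))=0\qquad\text{for }j<\beta.
\end{equation}

Let $w<\beta-m$. Then $\Kos_w(\tau_{\leq\beta}\mathcal K)=0$ by \eqref{upper} and \eqref{lower}. By Lemma \ref{stalk}, the truncation discards nothing of weight $w$ from $P^1_{A,0}$. So Lemma \ref{koszul}(2) shows that the virtual Frobenius module $\sum_A(-1)^{|A|}[P^1_{A,0}]$ involves only weights $\geq\beta-m$. The parity of $a+b$ is the same for all $\bd_A$. Hence Lemma \ref{stalk} gives, for $q=p^e$,
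\begin{equation}\label{powersum}
(1-q^{-1})\sum_A(-1)^{|A|}M_{N_A}(\bd_A)=\sum_\gamma n_\gamma\gamma^e.
\end{equation}
Here the $\gamma$ are distinct and satisfy $|\gamma|\leq p^{-(\beta-m)/2}$, and neither they nor the integers $n_\gamma$ depend on $e$.

It remains to bound $\sum|n_\gamma|$, which we do as in \cite[Lemmas 2.11 and 4.6]{S20}. By the functional equation, $M_N(\bd)$ is symmetric in $d_1,\dots,d_r,N-e_1,\dots,N-e_s$, and it vanishes unless these lie in $[0,N]$. Putting them in increasing order, we may assume $a+b\leq RN$. The variety $Z_k\subseteq\mathbb A^{a+b}$ is defined by $k$ equations of degree $\leq R$. By \cite[Theorem 12]{K01}, its compactly supported Betti numbers sum to at most $3(R+2)^{k+a+b}$. So \eqref{orth} expresses the left side of \eqref{powersum} as a signed sum of $O(C^N)$ $e$th powers of numbers independent of $e$. Distinct exponential functions are linearly independent, so $\sum|n_\gamma|=O(C^N)$. The proposition follows from \eqref{beta}.
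\end{proof}

\section{Analysis of the main term}\label{s-main}

In this section we solve the recurrence and deduce Theorem \ref{main}. Put $x_i=q^{\alpha_i}$ and $x^S=\prod_{i\in S}x_i$. The left side of Theorem \ref{main} is the symmetric polynomial
\[\mathcal M_N(x)=\sum_\bd M_N(\bd)\prod_{i=1}^rx_i^{d_i}\prod_{j=1}^sx_{r+j}^{N-e_j}.\]
Define symmetric polynomials $B_N(x)$ by
\begin{equation}\label{generating}
B(t,x)=\sum_{N\geq0}B_N(x)t^N=\prod_{S\in\Lambda}(1-x^St)\sum_{N\geq0}\mathcal M_N(x)t^N.
\end{equation}
The polynomial $B_N$ has degree $\leq N$ in each variable, and its coefficients are the sums in Proposition \ref{recurrence}. Our assumption on $q$ says that $Cq^{-1/(4R)}\leq\frac12$. So $B(t,x)$ converges when $|t|$ and all the $|x_i|$ are close to $1$.

\begin{lemma}\label{residue}
For each $S\in\Lambda$,
\[B(1/x^S,x)=\mathcal D_S(\alpha)\prod_{S'\neq S}(1-x^{S'}/x^S).\]
\end{lemma}

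\begin{proof}
By symmetry we may take $S=\{r+1,\dots,r+s\}$. Use the variables $x_1,\dots,x_r$ and $y_j=1/x_{r+j}$. Then $x^{S'}/x^S$, $\mathcal M_N/(x^S)^N$ and $B_N/(x^S)^N$ are polynomials. By Proposition \ref{recurrence}, the series $\sum_NB_N/(x^S)^N$ converges uniformly on a polydisc of radius greater than $1$.

If $N\geq\max(a,b)$, then $Z_N=Z_{N+1}=\{F^+=G^+\}$. So by \eqref{orth}, $\mathcal M_N/(x^S)^N$ tends coefficientwise to the power series defining $\mathcal D_S$. By \eqref{generating}, the partial sum $\sum_{k\leq N}B_k/(x^S)^k$ is the coefficient of $t^N$ in
\[\prod_{S'\neq S}(1-tx^{S'}/x^S)\sum_kt^k\mathcal M_k/(x^S)^k.\]
Letting $N\to\infty$ proves the identity of power series. It also gives the meromorphic continuation of $\mathcal D_S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $l\in\mathbb Z$ put
\[h_l=\sum_{S\in\Lambda}\frac{(x^S)^l}{\prod_{S'\neq S}(1-x^{S'}/x^S)}.\]
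For $l\geq0$ this is the complete symmetric polynomial of degree $l$ in the $x^S$. It vanishes for $-m<l<0$. For $l\leq-m$ it is $\pm\prod_S(x^S)^{-1}$ times the complete symmetric polynomial of degree $-l-m$ in the $1/x^S$. Thus $h_l$ is a Laurent polynomial, and $|h_l|\leq(|l|+1)^m$ when all $|x_i|=1$.

By \eqref{generating} and Lemma \ref{residue},
\[\mathcal M_N=\sum_{k=0}^NB_kh_{N-k},\qquad\sum_{S\in\Lambda}(x^S)^N\mathcal D_S(\alpha)=\sum_{k=0}^\infty B_kh_{N-k}.\]
The second identity shows that the main term is holomorphic near $|x_i|=1$. By Proposition \ref{recurrence}, the difference of the two is
\[\ll q^{m+2}\sum_{k\geq n}(k+1)^{r+s}(k-N+1)^m\left(Cq^{-\frac1{4R}}\right)^k\ll n^{r+s}C^nq^{m+2-\frac n{4R}}.\qedhere\]
\end{proof}

Corollary \ref{absolute} follows, because $\epsilon_\chi^{-k}L(\frac12,\chi)^{2k}=|L(\frac12,\chi)|^{2k}$, and because $Cq^{-1/(8k)}\leq\frac12$ under its hypothesis.

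\section{Failure of the hypothesis for small $w$}\label{s-hyp}

We now work over $\overline{\mathbb F}_p$ and ignore Tate twists. Let $\Prim_n$ be the smooth $n$-dimensional variety parameterizing $S_{n,q}$. Let $L_n$ be Katz's lisse sheaf of rank $n-1$ on it, whose stalk at $\chi$ is $H^1_c(\mathbb A^1,\mathcal L_\chi)$. For $n\geq4$ its monodromy group contains $SL_{n-1}$ \cite[Theorem 5.1]{K13}. Hypothesis $\operatorname H(n,r,s,w)$ of \cite{S20} asserts that
\[H^j_c(\Prim_n,\mathcal F)=0\qquad\text{for }j>n+w.\]
Here $\mathcal F$ is any irreducible summand of a sheaf $\det(L_n)^{-s}\otimes\bigotimes_{i=1}^{r+s}\wedge^{d_i}L_n$ that is not a summand of $L_n^{\otimes a}\otimes L_n^{\vee\otimes b}$ for any $a,b\leq n-1$.

We construct classes on the diagonal that violate this. For an integer $d$, give $\mathbb A^d\times\mathbb A^d$ coordinates $x_i,y_j$. Let $\mathcal Z$ be the set where $x$ and $y$ agree as multisets. A \emph{matching} is a set of pairs $(i,j)$ with distinct first entries and distinct second entries. Let $\mathcal E$ be the $S_d\times S_d$-equivariant complex with
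\[\mathcal E^h=\bigoplus_{\text{matchings }M,\ |M|=h}\Ql{}_{,\{x_i=y_j\text{ for }(i,j)\in M\}}\otimes\det M,\]
whose differential is the alternating sum of the restriction maps.

\begin{lemma}\label{chess}
For infinitely many multiples $d$ of $12$, the group $H_c^{4d/3}(\mathcal Z,\mathcal E)$ contains $[\kappa]\boxtimes[\kappa]$, where $\kappa=(\frac d4,\frac d4,\frac d4,\frac d4)$.
\end{lemma}

\begin{proof}
Take a point of $\mathcal Z$ where the values of $x$ have multiplicities $e_1,e_2,\dots$. The stalk of $\mathcal E$ there is the tensor product of the augmented cochain complexes of the simplicial complexes of matchings between two sets of size $e_i$. For $e=1$ this factor is acyclic. For $e=3$ the simplicial complex is connected, with $9$ vertices, $18$ edges and $6$ triangles, and each edge lies in just one triangle. So it collapses to a graph. The factor therefore has cohomology only for $h=2$, where it is a $4$-dimensional representation $\Gamma$ of $S_3\times S_3$.

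Let $d=3k$. Each way of grouping the coordinates into $k$ blocks, each of three $x$'s and three $y$'s, gives a subspace $F\cong\mathbb A^k$ of $\mathcal Z$ on which every block is constant. Let $F^\circ\subseteq F$ be the set where different blocks take different values. Every proper partition of $3$ has a part $1$, so $F^\circ$ is open in the cohomological support of $\mathcal E|_{\mathcal Z}$. Restricting to $F$, and to matchings within blocks, gives a map $\mathcal E|_{\mathcal Z}\to\Gamma^{\otimes k}\otimes\Ql{}_{,F}[-2k]$ that is an isomorphism over $F^\circ$. Since $F^\circ$ meets no other $F'$, the composite
\[\bigoplus_FH_c^{2k}(F^\circ)\otimes\Gamma^{\otimes k}\to H_c^{4k}(\mathcal Z,\mathcal E)\to\bigoplus_FH_c^{2k}(F)\otimes\Gamma^{\otimes k}\]
is an isomorphism. All degrees are even, so permuting the blocks introduces no signs. Thus the middle group contains the representation induced from $\Gamma^{\otimes k}$ on $(S_3\times S_3)\wr S_k$.

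Under Schur--Weyl duality for $GL_4\times GL_4$, this induced representation corresponds to $\operatorname{Sym}^k\Gamma'$, where $\Gamma'$ corresponds to $\Gamma$. Each irreducible representation of $S_3$ corresponds to a representation of $GL_4$ of at least four times its dimension. So $\dim\Gamma'\geq64>30=\dim(SL_4\times SL_4)$. It follows that $\operatorname{Sym}^k\Gamma'$ has nonzero $SL_4\times SL_4$-invariants for infinitely many $k$. Such invariants correspond to $[\kappa]\boxtimes[\kappa]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{false}]
Take $d$ large, as in Lemma \ref{chess}. The space $\Witt_d$ of all even characters modulo $x^{d+1}$ is the union of the trivial character and the $\Prim_n$ with $n\leq d$. On $\mathbb A^{2d}\times\Witt_d$ let $\mathcal L=\bigotimes_i\mathcal L_\chi(x_i)\otimes\bigotimes_j\mathcal L_\chi^\vee(y_j)$. By the proof of \cite[Lemma 2.9]{S20}, its compactly supported pushforward to $\mathbb A^{2d}$ is equivariantly isomorphic to $\Ql{}_{,\mathcal Z}[-2d]$. Let $\mathcal C$ be the $[\kappa]\boxtimes[\kappa]$-multiplicity space in the compactly supported pushforward of $\mathcal E\otimes\mathcal L[2d]$ to $\Witt_d$. By the projection formula and Lemma \ref{chess},
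\begin{equation}\label{nonzero}
H_c^{4d/3}(\Witt_d,\mathcal C)\neq0.
\end{equation}

The contribution of $\mathcal E^h$ is induced from $S_h\times S_{d-h}\times S_{d-h}$, where $S_h$ is embedded diagonally and acts by the sign character. It enters $\mathcal C$ only if some partition of $h$ and its transpose both fit inside $\kappa$. This forces $h\leq16$. At the trivial character the groups $S_{d-h}$ act trivially, which also forces $d-h\leq d/4$. So $\mathcal C$ vanishes there.

On $\Prim_n$, the K\"unneth formula shows that a matching of size $h$ contributes $L_n^{\otimes(d-h)}\otimes L_n^{\vee\otimes(d-h)}$ in degree $h$. The differentials are contractions. The symmetric groups act by permutations twisted by the sign, since $L_n$ is an $H^1_c$. Thus $\mathcal C|_{\Prim_n}$ lies in degrees $0,\dots,16$, and it is dual to the Littlewood complex of the pair of partitions $(4^{d/4}),(4^{d/4})$. When the rank is at least the sum of the lengths of the two partitions, that complex resolves the corresponding irreducible representation \cite[\S5]{SSW}. So for $n>d/2$ we have $\mathcal C|_{\Prim_n}\cong V(L_n)$, where $V$ has highest weight
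\[(4^{d/4},0,\dots,0,(-4)^{d/4}).\]

The strata with $n\leq d/2$ contribute only in degrees $\leq d+16<4d/3$. By \eqref{nonzero}, therefore, $H_c^{4d/3}(\Prim_n,V(L_n))\neq0$ for some $n\leq d$. For dimension reasons $n\geq2d/3$.

The sheaf $V(L_n)$ is irreducible, and it is a summand of
\[\det(L_n)^{-4}\otimes(\wedge^{d/4}L_n)^{\otimes4}\otimes(\wedge^{n-1-d/4}L_n)^{\otimes4}.\]
In the highest weight of any twist of $V$ by a power of the determinant, either the positive or the negative entries have total absolute value at least $d>n-1$. So $V(L_n)$ is not a summand of $L_n^{\otimes a}\otimes L_n^{\vee\otimes b}$ with $a,b\leq n-1$. Hence $\operatorname H(n,4,4,w)$ requires $w\geq4d/3-n\geq n/3$.
\end{proof}

\end{document}
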